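# The Elliptic Difference Painlevé Equation and Principal $E_8$-Bundles

Claude

*Autonomous unpublished manuscript*

**Abstract.** The space of initial conditions of the elliptic Painlevé equation, when it has no $(-2)$-curves, is shown to be a moduli space of principal $E_8$-bundles on an elliptic ruled surface. The affine Weyl group acts by Hecke modifications. This gives an explicit Lax pair with structure group $E_8$, whose gauge class is a complete invariant of the Weyl group orbit for nonresonant parameters.

## 1 Introduction

Sakai [Sa] derived the discrete Painlevé equations from blow-ups of $\mathbb P^2$ at nine points. The elliptic equation corresponds to nine points on a smooth cubic $C$. Its symmetry group $W=W(E_8^{(1)})$ comes from the Picard lattice of the blow-up $X$. It is natural to ask whether the surface and its dynamics can be obtained from the Lie group $E_8$ itself.

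Lax formulations of the elliptic equation were found by Yamada [Y] and Rains [R1], and developed in [OR, R2]. For the additive and multiplicative equations of type $E_8^{(1)}$, see [B, N] for example. These are linear systems for general linear groups, and part of $W$ acts on them by integral transformations.

A different picture is known for the sixth Painlevé equation. Noumi and Yamada [NY] found a Lax operator in the loop algebra of $\mathfrak{so}(8)$, on which all of $W(D_4^{(1)})$ acts by gauge transformations.

On the geometric side, the Brieskorn–Grothendieck theory [Sl] constructs Kleinian singularities from simple groups. Building on [FMW, HS], Grojnowski and Shepherd-Barron [GS] and Davis [D] constructed the blow-ups of $\mathbb P^2$ at $l$ points from $E_l$-bundles on an elliptic curve, for $5\le l\le 8$. For nine points there are constructions in the opposite direction, which attach affine $E_8$-bundles to a given surface [CL]. We know of no earlier construction of Sakai's elliptic family and its dynamics from the group.

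In this paper we give such a construction. Let $\Sigma\to C$ be the ruled surface defined by a fifth root of the normal bundle of $C$ in $X$. It has two disjoint sections $\Sigma_0,\Sigma_\infty$. Consider $\mu_5$-equivariant $E_8$-bundles of instanton number one on $\Sigma$, prescribed on $\Sigma_0$ and stable on $\Sigma_\infty$ in the sense of Definition 1. For every $X$ without $(-2)$-curves we prove the following.

* The moduli space of these bundles, up to translations of $\Sigma$, is the whole surface $X\setminus C$. The Cremona action of $W$ is Hecke modification along $\Sigma_0$ (Theorem 1).
* If the normal bundle of $C$ is non-torsion, two such bundles are algebraically isomorphic off $\Sigma_0\cup\Sigma_\infty$, up to translation, exactly when they lie in one $W$-orbit (Theorem 2).

In particular, the elliptic Painlevé equation is the compatibility condition of an explicit $E_8$ linear problem. Unlike that of [Y], this problem has two spectral variables, one elliptic and one multiplicative.

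Section 2 fixes the notation for the Painlevé equation. The bundles, the Lax equations and the Hecke modifications are defined in Section 3. Section 4 gives a normal form for the bundles, and Section 5 contains the two theorems. Appendix A discusses a relation with instantons.

We end the introduction with the observation behind the construction. The node of mark $5$ in the diagram $E_8^{(1)}$ defines a grading of the loop algebra with
$$\mathfrak L_0=\mathfrak{sl}_5\oplus\mathfrak{sl}_5,\qquad \mathfrak L_1=\Lambda^2\mathbb C^5\otimes\mathbb C^5 .$$
The conjugates of a root vector in $\mathfrak L_1$ form the cone over $\mathrm{Gr}(2,5)\times\mathbb P^4$. Its torus quotient is $\mathbb P^2$ blown up at four points (compare [SS]). The cubic will appear in this quotient as the locus where a bundle of rank five is unstable. The other five exceptional curves will consist of the bundles that are nontrivial on every fibre of $\Sigma$.

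## 2 The elliptic Painlevé equation

Let $\Omega=\mathbb Z+\mathbb Z\omega$, $C=\mathbb C/\Omega$ and $\mathbf e(a)=\exp(2\pi ia)$. Let $[z]$ be the odd Jacobi theta function, normalized by $[z]=z+O(z^3)$. Denote by $\mathcal L(a)$ the line bundle on $C$ whose sections satisfy $\phi(z+1)=\phi(z)$ and $\phi(z+\omega)=\mathbf e(a)\phi(z)$. For $a\notin\Omega$ it has no cohomology, and
$$K(z;a)=\frac{[a-z]}{[a][z]}$$
is its unique meromorphic section with a single simple pole, at $0$, of residue $1$.

Let $\mathrm{Pic}=\mathbb ZH\oplus\mathbb ZE_1\oplus\dots\oplus\mathbb ZE_9$, with the intersection form $\mathrm{diag}(1,-1,\dots,-1)$. Put $\delta=3H-\sum E_i$ and $Q=\delta^\perp$. The real roots are the $\beta\in Q$ with $\beta\cdot\beta=-2$. The simple roots are
$$\alpha_0=H-E_1-E_2-E_3,\qquad \alpha_i=E_i-E_{i+1}\quad(1\le i\le 8).$$
The reflections $s_i(\lambda)=\lambda+(\lambda\cdot\alpha_i)\alpha_i$ generate $W$.

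A *parameter* is a homomorphism $x:\mathrm{Pic}\to\mathbb C$. We write $h=x(H)$, $u_i=x(E_i)$ and $wx=x\circ w^{-1}$. We call $x$ *unnodal* if $x(\beta)\notin\Omega$ for all real roots $\beta$. We call it *nonresonant* if, in addition, $x(\delta)$ is non-torsion in $C$. **All parameters below are unnodal.**

Embed $C$ in $\mathbb P^2$ by a vector $p(z)$ of theta functions of order three, so that
$$\det(p(z_1),p(z_2),p(z_3))=\mathrm{const}\cdot[h-z_1-z_2-z_3]\prod_{i<j}[z_i-z_j].\tag{1}$$
Let $X_x$ be the blow-up at the nine points $p_i=p(u_i)$. The strict transform of the cubic is again denoted by $C$.

For $w\in W$ there is a unique isomorphism $w:X_x\to X_{wx}$ inducing $w$ on $\mathrm{Pic}$, and it preserves $C$ [Sa]. The reflections $s_1,\dots,s_8$ renumber the points, and $s_0$ is the quadratic transformation. The elliptic Painlevé equation is the evolution $(x,P)\mapsto(wx,wP)$ for a translation $w\in W$. It agrees with the equation of [Y] under the usual identification of $X_x$ with an eight-point blow-up of $\mathbb P^1\times\mathbb P^1$.

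Let $Y_x$ be the blow-up at $p_1,\dots,p_4$ only, and put
$$X_x^0=X_x\setminus(C\cup E_5\cup\dots\cup E_9)=Y_x\setminus C .$$
Let $V$ have basis $v_0,\dots,v_4$. Call a plane $\Pi\subset V$ *regular* if the five coordinate forms are nonzero on $\Pi$ and no three of them are proportional there. Their kernels are five points of the line $\mathbb P(\Pi)$.

Classically, $Y_x$ is the quotient of the set of regular planes by the diagonal torus. Equivalently, it is the space of these five-point configurations [DO, SS]. A general point $P=\mathbb Cp$ corresponds to
$$\Pi(P)=\{c\in V: c_0p+c_1p_1+\dots+c_4p_4=0\}.\tag{2}$$
For $\{a,b,c,d\}=\{1,2,3,4\}$, the Plücker coordinates $\pi_{0a}$ and $\pi_{ab}$ vanish exactly on the lines of classes $E_a$ and $H-E_c-E_d$, respectively.

Put $u_0=u_1+u_2+u_3+u_4-h$. The points $u_0,\dots,u_4\in C$ are distinct, because their differences are values of $x$ on real roots. For $\mu\in C$, let $\kappa_\mu:C\to\mathbb P^1$ be the double cover identifying $z$ with $\mu-z$.

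**Lemma 1.** *The curve $C\subset Y_x$ consists of the configurations $(\kappa_\mu(u_0),\dots,\kappa_\mu(u_4))$, $\mu\in C$.*

*Proof.* Let $z$ be general, and let $g$ be a theta function of order two whose zeros add up to $\mu=z+u_0$. The function
$$s\mapsto \frac{p(s)g(s)}{[s-z][s-u_1]\cdots[s-u_4]}$$
is elliptic, so its residues give a linear relation among $p(z),p_1,\dots,p_4$. These relations fill the plane (2). Its coordinate forms are therefore proportional to the evaluations of $g$ at $z,u_1,\dots,u_4$. Since $\kappa_\mu(z)=\kappa_\mu(u_0)$, the point $p(z)$ is the stated configuration. That configuration is regular for every $\mu$, so the equality holds for all $z$ by continuity. ∎

## 3 The bundles and the Lax equations

Let $G$ be the complex group $E_8$, with maximal torus $T$ and Lie algebras $\mathfrak g\supset\mathfrak t$. The character lattice of $T$ is identified with $Q/\mathbb Z\delta$. Since $G=\mathrm{Aut}(\mathfrak g)$, a principal bundle $\mathcal P$ is equivalent to its Lie algebra bundle $\mathrm{ad}\,\mathcal P$.

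Put $d(\beta)=\beta\cdot(E_5+\dots+E_9)$. Then $d(\alpha_4)=1$, the other simple roots have degree $0$, and $d(\delta)=5$. Let $\eta=\mathbf e(1/5)$, and define $\sigma\in T$ by $\beta(\sigma)=\eta^{d(\beta)}$. We realize the loop group of type $E_8^{(1)}$ as
$$\mathcal G=\{g\in G(\mathbb C((\zeta))) : g(\eta\zeta)=\sigma g(\zeta)\sigma^{-1}\}.$$
Its intersections with $G(\mathbb C[[\zeta]])$ and $G(\mathbb C[\zeta^{-1}])$ are denoted by $\mathcal G^+$ and $\mathcal G^-$.

Let $\mathfrak L_k\subset\mathfrak g\zeta^k$ be the part of degree $k$ of its Lie algebra. It is spanned by root vectors $e_\beta$ for the real roots with $d(\beta)=k$, together with $\mathfrak t\zeta^k$ if $5\mid k$. The centralizer $L$ of $\sigma$ is $(SL(V)\times SL(V'))/\mu_5$, where $V'$ has basis $v_5,\dots,v_9$. We have $\mathfrak L_1=\Lambda^2V\otimes V'$, with roots
$$v_0\wedge v_a\otimes v_j\ \leftrightarrow\ E_a-E_j,\qquad v_a\wedge v_b\otimes v_j\ \leftrightarrow\ H-E_c-E_d-E_j .\tag{3}$$
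The $L$-orbit of a root vector in $\mathfrak L_1$ is
$$\mathcal N=\{\pi\otimes y:\ \pi\ne0\text{ decomposable},\ y\neq0\}.$$

Put $q=\mathbf e(x(\delta)/5)$. There is a unique $m_x\in T$ such that the automorphism $\gamma_x(g)(\zeta)=m_xg(q\zeta)m_x^{-1}$ multiplies every $e_\beta$ by $\mathbf e(x(\beta))$.

Define $\Sigma$ as the quotient of $\mathbb C\times\mathbb P^1$ by
$$(z,\zeta)\sim(z+1,\zeta)\sim(z+\omega,q^{-1}\zeta).$$
Let $\Sigma_0,\Sigma_\infty$ be the sections $\zeta=0,\infty$, and let $\Sigma^\circ$ be their complement. The maps $(z,\zeta)\mapsto(z+c,c'\zeta)$ are the *translations* of $\Sigma$.

Let $\mathcal P_x$ be the $G$-bundle on $\Sigma$ whose sections satisfy
$$Y(z+1,\zeta)=Y(z,\zeta),\qquad Y(z+\omega,\zeta)=m_xY(z,q\zeta).\tag{4}$$
It has a natural reduction to $T$, and translations lift to it. It is $\mu_5$-equivariant for $(z,\zeta,g)\mapsto(z,\eta\zeta,\sigma g)$. Local sections of principal bundles are called *frames*. A frame $S$ is *equivariant* if $\eta\cdot S(z,\zeta)=S(z,\eta\zeta)\sigma$.

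**Definition 1.** A *framed bundle of type $x$* is a $\mu_5$-equivariant $G$-bundle $\mathcal P$ on $\Sigma$ with an equivariant isomorphism $\mathcal P|_{\Sigma_0}\cong\mathcal P_x|_{\Sigma_0}$. It is *admissible* if:

(a) $c_2(\mathrm{ad}\,\mathcal P)=60$, that is, the instanton number is one;

(b) $\eta$ acts on the fibres over $\Sigma_\infty$ by conjugates of $\sigma$, so that $\mathcal P|_{\Sigma_\infty}$ reduces canonically to $L$, and the two associated $\mathbb P^4$-bundles are projectivizations of stable vector bundles.

Let $M_x$ be the set of isomorphism classes of admissible bundles of type $x$, modulo translations and changes of framing by $T$. Let $M_x^0\subset M_x$ consist of the bundles that are trivial on some fibre of $\Sigma\to C$.

We now construct examples. Let $z_0\in\mathbb C$, $F\in\mathcal N$ and $t=z-z_0$. Complete $F$ to an $\mathfrak{sl}_2$-triple in degrees $1,0,-1$. Let $\varphi:SL_2\to\mathcal G$ be the corresponding homomorphism, with $F$ upper triangular.

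**Definition 2.** The framed bundle $\mathcal P_x(z_0,F)$ equals $\mathcal P_x$ off the fibre $z=z_0$. Near this fibre its holomorphic frames are
$$S_0=\exp(F/t)\quad(\zeta\ne\infty),\qquad S_\infty=\varphi\begin{pmatrix}1/t&0\\1&t\end{pmatrix}\quad(\zeta\neq0).$$

This defines a bundle, because
$$S_0^{-1}S_\infty=\varphi\begin{pmatrix}0&-1\\1&t\end{pmatrix}\tag{5}$$
is holomorphic at $t=0$. By Hartogs' theorem, it does not depend on the choice of the triple.

As in [EK], we can express the bundle by a $\bar\partial$-operator with values in the loop algebra. Let $\chi(t)$ be a smooth function, supported in a small disc and equal to $1$ near $0$. Put $\rho=t^{-1}\partial\chi/\partial\bar t$ and
$$A(z,\zeta)=\sum_{j,k\in\mathbb Z}\rho(z-z_0-j-k\omega)\,\gamma_x^k(F).$$
In the smooth frame $\exp(\chi F/t)$, the holomorphic sections over $\Sigma^\circ$ are the local solutions of (4) and
$$\text{(L1)}\qquad \partial_{\bar z}Y+AY=0 .$$
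The coefficient $A$ is linear in $\zeta$. The Painlevé variable $P$ will enter through $F=\pi(P)\otimes(v_5+\dots+v_9)$, where $\pi(P)$ is the Plücker vector of (2).

For a second set of data $(\dot x,\dot z_0,\dot F)$ with $\dot x(\delta)=x(\delta)$, the second Lax equation is
$$\text{(L2)}\qquad \dot Y=BY .$$
Here $B(z,\cdot)\in\mathcal G$ is smooth in $z$, and is a Laurent polynomial in $\zeta$ of bounded degree. Compatibility means that
$$\partial_{\bar z}B=BA-\dot AB,\qquad B(z+1,\zeta)=B(z,\zeta),\qquad B(z+\omega,\zeta)\,m_x=m_{\dot x}\,B(z,q\zeta).\tag{6}$$
A solution of (6) is the same as an equivariant isomorphism of the two bundles over $\Sigma^\circ$ that is meromorphic on $\Sigma$. We call such an isomorphism a *gauge transformation*.

It remains to define the action of $W$.

**Lemma 2.** *For a framed bundle, the $T$-reduction on $\Sigma_0$ extends uniquely to a $\mu_5$-invariant $T$-reduction on the formal neighbourhood of $\Sigma_0$.*

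*Proof.* At order $k$, the obstruction and the ambiguity lie in $H^1$ and $H^0$ of $\bigoplus\mathcal L(x(\beta))$. The sum is over the real roots of degree $k$, so both groups vanish. ∎

An *adapted frame* is an equivariant formal frame $\Phi$ of this reduction, over a disc in $z$, which equals the framing at $\zeta=0$. It is unique up to a $T$-valued right factor $1+O(\zeta^5)$.

Let $\widehat N\subset\mathcal G$ consist of the elements $\bar n\zeta^\nu$, where $\bar n$ normalizes $T$ and $\nu$ is a cocharacter of $T$. Then $\widehat N/T=W$. If $n\in\widehat N$ represents $w$, then $\gamma_{wx}\circ\mathrm{Ad}\,n=\mathrm{Ad}\,n\circ\gamma_x$. As $G$ has trivial centre, this gives
$$m_{wx}\,n(q\zeta)=n(\zeta)\,m_x.\tag{7}$$

**Definition 3.** The *Hecke modification* $H_n\mathcal P$ equals $\mathcal P$ off $\Sigma_0$ and has the adapted frames $\Phi n^{-1}$.

Only a finite jet of $\Phi$ is needed here, so no convergence question arises. The construction also works in holomorphic families. By (7), $H_n\mathcal P$ has type $wx$.

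The two adjoint bundles have a common subsheaf whose quotients are filtered by line bundles of degree zero on $\Sigma_0$. Their Euler characteristics are therefore equal, and hence so are their $c_2$. Condition (b) is unaffected.

Finally, $H_{n'}H_n=H_{n'n}$, and a translation of $\Sigma$ changes $n$ only by an element of $T$. We obtain an action $w:M_x\to M_{wx}$ of $W$.

## 4 Some properties of the bundles

**Lemma 3.** *The framed bundles of type $x$ that satisfy (a) and are trivial on some fibre are exactly the $\mathcal P_x(z_0,F)$. The bundle determines $z_0$ modulo $\Omega$, and it determines $F$ once $z_0$ is chosen.*

*Proof.* Suppose that $\mathcal P$ is trivial on some fibre. Then it is trivial on all but finitely many fibres. Off these, the framing extends uniquely to an equivariant isomorphism with $\mathcal P_x$, which we call the *standard trivialization*. By Riemann–Roch,
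$$c_2(\mathrm{ad}\,\mathcal P)=\operatorname{length}R^1\mathrm{pr}_*\big(\mathrm{ad}\,\mathcal P(-\Sigma_0)\big),\qquad \mathrm{pr}:\Sigma\to C.\tag{8}$$

In the two-dimensional representation of $SL_2$, the matrix (5) defines the extension of $\mathcal O(1)$ by $\mathcal O(-1)$ with class $t$. The corresponding length is $1$. For the symmetric square it is $4$, since $c_2(\mathrm{Sym}^2)=4c_2$. Under a root $SL_2$, the algebra $\mathfrak g$ is the sum of one triplet, $56$ doublets and trivial summands. Thus $\mathcal P_x(z_0,F)$ satisfies (a).

Conversely, assume (a). A fibre of dominant splitting type $\nu\ne0$ contributes at least $\sum_{\beta>0}\langle\beta,\nu\rangle$ to (8), where the sum is over the positive roots of $E_8$. This number is $58$ for the highest coroot and at least $92$ otherwise. So there is exactly one nontrivial fibre $z=z_0$, and its type is a coroot.

On that fibre $H^1(\mathrm{ad})$ has dimension one, and the family (5) has nonzero Kodaira–Spencer class. That family is therefore complete. Forgetting equivariance, $\mathcal P$ is locally its pull-back by a function $s(t)$. Formula (8) shows that $s$ has a simple zero.

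The standard trivialization differs from the trivialization of the model by a function $g(t)\in G$. Comparison along $\zeta=0$ shows that $g$ is holomorphic at $0$. Hence, for finite $\zeta$, the bundle has a frame $S=\exp(\tilde F(t)/t)$. Here $\tilde F(t)/\zeta$ is a holomorphic curve in the minimal nilpotent orbit $O_{\min}\subset\mathfrak g$.

Write $F=\tilde F(0)$ and $\tilde F(t)=\mathrm{Ad}(\exp tZ(t))F$, with $Z(t)\in\mathfrak g$ holomorphic. We have $(\mathrm{ad}F)^3=0$ and $[F,[F,Z]]=2c(t)\zeta F$ for a scalar function $c$. Therefore
$$D:=\exp(-F/t)\,S=\exp\!\Big(tZ-[F,Z]+\frac{c(t)}{t}\zeta F\Big)\exp(-tZ).$$

Now we use equivariance. The frame $\sigma^{-1}S(\eta\zeta)\sigma$ differs from $S$ by a holomorphic right factor $1+O(\zeta)$. Comparing the polar parts in degree one gives $F\in\mathfrak L_1$.

It follows that $\sigma^{-1}D(\eta\zeta)\sigma$ differs from $D$ by the same factor. The term of degree one in $D$ is holomorphic in $t$, and the term of degree two has polar part $c(0)\zeta F/t$. Comparing these polar parts gives $\eta c(0)=c(0)$, so $c(0)=0$. Thus $D$ is holomorphic, and $\exp(F/t)$ is a frame.

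To see that $F\in\mathcal N$, we use Vinberg's argument [V]. For every $F\in\mathfrak L_1\cap\zeta O_{\min}$ we have $[\mathfrak g,F]\cap\mathfrak L_1=[\mathfrak L_0,F]$. So all $L$-orbits in this intersection are open, and hence closed. Since $\mathbb P(O_{\min})$ is compact, the orbit of $F$ is closed in $\mathbb P(\mathfrak L_1)$. It is therefore the highest weight orbit.

By Hartogs' theorem, $\mathcal P\cong\mathcal P_x(z_0,F)$. Finally, $F/t$ is the polar part in degree one of any frame normalized at $\zeta=0$, which proves uniqueness. ∎

Write an adapted frame of $\mathcal P_x(z_0,F)$ in the standard trivialization as $\Phi=\exp(\phi_1+\phi_2+\cdots)$, with $\phi_k(z)\in\mathfrak L_k$. Then $\phi_1$ does not depend on the choice of $\Phi$. It is $1$-periodic, satisfies $\phi_1(z+\omega)=\gamma_x\phi_1(z)$, and has polar part $F/t$. If $F=\sum F_\beta e_\beta$, it follows that
$$\phi_1(z)=\sum_{d(\beta)=1}F_\beta\,K(z-z_0;x(\beta))\,e_\beta .\tag{9}$$
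Similar coordinates, given by poles and residues, are used for elliptic zastava spaces [FMP].

The next lemma shows how the cubic appears.

**Lemma 4.** *Let $F=\pi\otimes y$, and let $\Pi$ be the plane of $\pi$. Then $\mathcal P_x(z_0,F)$ is admissible if and only if all coordinates of $y$ are nonzero, $\Pi$ is regular, and the corresponding point of $Y_x$ is not on $C$.*

*Proof.* At $\zeta=\infty$ we have $S_\infty=\varphi(\mathrm{diag}(1/t,t))$. Projectively, this acts by $1/t$ on $\Pi$ and on $\mathbb Cy$, and by $1$ on suitable complements. Put
$$\mathcal V=\bigoplus_{a=0}^4\mathcal L(u_a),\qquad \mathcal V'=\bigoplus_{j=5}^9\mathcal L(-u_j).$$
By (3), the two bundles in (b) are $\tilde{\mathcal V}\supset\mathcal V$ and $\tilde{\mathcal V}'\supset\mathcal V'$. They are obtained by allowing a simple pole at $z_0$, with residue in $\Pi$ and $\mathbb Cy$ respectively. Their slopes are $2/5$ and $1/5$.

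For a proper subbundle $\tilde{\mathcal F}\subset\tilde{\mathcal V}$, the intersection $\mathcal F=\tilde{\mathcal F}\cap\mathcal V$ is a subbundle of $\mathcal V$, and
$$\deg\tilde{\mathcal F}=\deg\mathcal F+\dim(\mathcal F_{z_0}\cap\Pi).$$
The summands of $\mathcal V$ are pairwise nonisomorphic. So $\deg\mathcal F\le0$, with equality exactly for the sums of some of them. The same holds for $\mathcal V'$. It follows at once that $\tilde{\mathcal V}'$ is stable if and only if no coordinate of $y$ vanishes.

A subbundle $\mathcal F$ of degree zero destabilizes $\tilde{\mathcal V}$ in exactly two cases:

* it has rank at most two and $\mathcal F_{z_0}$ meets $\Pi$;
* it has rank at most four and $\mathcal F_{z_0}$ contains $\Pi$.

Such an $\mathcal F$ exists if and only if $\Pi$ is not regular.

Let $\Pi$ be regular. The only remaining possibility is that $\mathcal F$ has rank $2$, degree $-1$ and fibre $\mathcal F_{z_0}=\Pi$. Such an $\mathcal F$ is stable, because $\Pi$ contains no coordinate axis.

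For any stable $\mathcal F$ of rank $2$ and degree $-1$, the space $\mathrm{Hom}(\mathcal F,\mathcal L(c))$ is one-dimensional and is spanned by a surjection. Under Atiyah's isomorphism $\mathbb P(\mathcal F)\cong\mathrm{Sym}^2C$ [A], the kernels are the sections formed by the divisors containing a given point. Hence the map sending $c$ to the kernel at $z_0$ is a double cover $\kappa_\mu:C\to\mathbb P(\mathcal F_{z_0})$. Twisting $\mathcal F$ by line bundles of degree zero gives every $\mu$.

So, if $\tilde{\mathcal V}$ is unstable, the configuration of $\Pi$ is $(\kappa_\mu(u_a))_a$. Conversely, for such a configuration, suitable multiples of the five maps $\mathcal F\to\mathcal L(u_a)$ send $\mathcal F_{z_0}$ onto $\Pi$. They give an injection $\mathcal F(z_0)\to\tilde{\mathcal V}$ from a bundle of slope $1/2$. Lemma 1 completes the proof. ∎

Translations in $z$ move $z_0$. The torus $T$ and the rescalings of $\zeta$ act on $F$ by all diagonal transformations of $V$ and $V'$. Lemmas 3 and 4 therefore give a bijection
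$$\iota^0:X_x^0\longrightarrow M_x^0 .\tag{10}$$
We say that $(z_0,F)$ *represents* $P$ if $\mathcal P_x(z_0,F)$ lies in the class $\iota^0(P)$.

**Lemma 5.** *For every element of $M_x$, some $w\in W$ maps it into $M^0_{wx}$.*

*Proof.* Restrict the bundle to one fibre. Every $\mu_5$-equivariant $G$-bundle on $\mathbb P^1$ reduces equivariantly to $T$ [MT]. So it has an algebraic equivariant frame on $\mathbb P^1\setminus\{0\}$. In this frame, an adapted frame is an element $g\in\mathcal G$.

Let $I^\pm\subset\mathcal G^\pm$ be the standard opposite Iwahori subgroups. We have the Birkhoff decomposition $\mathcal G=\bigcup_{n\in\widehat N} I^-nI^+$, and $nI^+n^{-1}\subset I^-I^+$ [K]. Hence $gn^{-1}\in\mathcal G^-\mathcal G^+$ for some $n$. This says that $H_n\mathcal P$ is trivial on the fibre. ∎

## 5 The compatibility

We compare the Hecke modifications with the Cremona transformations in four steps.

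1. The subgroup $W_L=\langle s_i: i\ne4\rangle$ acts by constant gauge transformations.
2. The reflection $s_4$ is computed explicitly.
3. The charts (10) are glued together.
4. Every gauge transformation is shown to be a Hecke modification.

**Step 1.**

**Lemma 6.** *For $w\in W_L$ and $P\in X_x^0$, we have $wP\in X^0_{wx}$ and $\iota^0(wP)=w\iota^0(P)$.*

*Proof.* The element $w$ permutes $E_5,\dots,E_9$ and has a constant representative $n\in L$. Then $H_n\mathcal P_x(z_0,F)=\mathcal P_{wx}(z_0,\mathrm{Ad}(n)F)$.

By (3), the induced isomorphism $Y_x\to Y_{wx}$ sends the line of class $\ell$ to the line of class $w\ell$. So does the Cremona transformation. An automorphism of $Y_x$ preserving each of the ten lines is the identity, so the two maps agree. ∎

**Step 2.**

**Lemma 7.** *For $P\in X_x^0$, we have $s_4\iota^0(P)\in M^0_{s_4x}$ if and only if $s_4P\in X^0_{s_4x}$. In that case $\iota^0(s_4P)=s_4\iota^0(P)$.*

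*Proof.* Let $(z_0,F)$ represent $P$. Put $\alpha=\alpha_4$ and $e_\alpha=v_0\wedge v_4\otimes v_5$. Let $\varphi_\alpha:SL_2\to\mathcal G$ be the root homomorphism, and let $n=\varphi_\alpha\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. The condition $s_4P\in X^0_{s_4x}$ means $P\notin E_4$, that is, $F_\alpha\neq0$.

Using (9), write
$$\Phi=\exp(ae_\alpha)\,\Phi^\flat,\qquad a=F_\alpha K(t;x(\alpha)),$$
so that $\log\Phi^\flat$ has no $e_\alpha$ component. Let $\Gamma$ be the set of roots $\gamma$ of degree zero with $\gamma\cdot\alpha=1$.

We have $d(s_4\beta)=d(\beta)+\beta\cdot\alpha$, and $\beta\cdot\alpha\geq-1$ unless $\beta\in\alpha+\mathbb Z\delta$. So $d(s_4\beta)\ge0$ for every root $\beta\ne\alpha$ of positive degree, with equality exactly for $\beta\in\alpha+\Gamma$. Consequently
$$n\Phi^\flat n^{-1}=R\,l,\qquad R=1+O(\zeta),\quad l\in L,$$
with coefficients holomorphic in $z$ away from $z_0$.

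If $F_\alpha=0$, then $\Phi n^{-1}\in n^{-1}\mathcal G^+$. The restriction of $H_n\mathcal P$ to a general fibre then has the splitting type of a coroot. So $H_n\mathcal P\notin M^0_{s_4x}$.

Suppose that $F_\alpha\ne0$. Then we can write
$$F=F_\alpha\exp\Big(\sum_{\gamma\in\Gamma}b_\gamma\,\mathrm{ad}\,e_\gamma\Big)e_\alpha .$$
Since $\mathrm{Ad}(n)[e_\gamma,e_\alpha]=e_\gamma$, formula (9) gives
$$l=\exp\Big(F_\alpha\sum_{\gamma\in\Gamma}b_\gamma K(t;x(\alpha+\gamma))\,e_\gamma\Big).$$
Put
$$\mathcal B=l^{-1}\varphi_\alpha\begin{pmatrix}1/a&0\\-1&a\end{pmatrix}\in\mathcal G^- .\tag{11}$$
A multiplication in $SL_2$ gives
$$\mathcal B\,\Phi n^{-1}=l^{-1}\exp(-e_\alpha/a)\,R\,l=1+O(\zeta).\tag{12}$$
Thus $H_n\mathcal P$ is trivial on a general fibre, and (12) is its adapted frame in the standard trivialization.

By Lemma 3, $H_n\mathcal P=\mathcal P_{s_4x}(z_0',F')$. We read off $(z_0',F')$ from the pole of the term of degree one in (12) at the zero of $a$:
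$$z_0'=z_0+x(\alpha),\qquad F'_\alpha=\frac{[x(\alpha)]^2}{F_\alpha},\qquad b'_\gamma=-\frac{F_\alpha}{[x(\alpha)]}\,\frac{[x(\gamma)]}{[x(\alpha+\gamma)]}\,b_\gamma .\tag{13}$$

It remains to interpret (13) in the plane. The plane $\Pi$ is spanned by $v_0+\sum_{i=1}^3b_{i0}v_i$ and $v_4+\sum_{i=1}^3b_{i4}v_i$. For $\{i,j,k\}=\{1,2,3\}$, the coordinates $b_{i0}$ and $b_{i4}$ belong to the roots $H-E_j-E_k-E_4$ and $E_i-E_4$.

Below, $\propto$ means equality up to a factor independent of $i$. For general $P=\mathbb Cp$, equation (2) gives
$$\frac{b_{i0}}{b_{i4}}\propto\frac{\det(p,p_j,p_k)}{\det(p_4,p_j,p_k)} .$$
Adding $\alpha$ to the two roots replaces $E_4$ by $E_5$. Hence (13) and (1) give
$$\frac{b'_{i0}}{b'_{i4}}=\frac{b_{i0}}{b_{i4}}\cdot\frac{[h-u_j-u_k-u_4]\,[u_i-u_5]}{[h-u_j-u_k-u_5]\,[u_i-u_4]}\ \propto\ \frac{\det(p,p_j,p_k)}{\det(p_5,p_j,p_k)} .$$
So $F'$ represents the same point of $\mathbb P^2$, with $p_4$ and $p_5$ interchanged. This is $s_4P$. The map (13) is holomorphic for $F_\alpha\ne0$ and preserves admissibility. The equality therefore extends to all $P\in X_x^0\setminus E_4$. ∎

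**Step 3.**

**Theorem 1 (The moduli space).** *For every unnodal $x$, the map (10) extends to a bijection*
$$\iota:X_x\setminus C\longrightarrow M_x$$
*with $\iota(wP)=w\iota(P)$ for all $w\in W$.*

*This bijection makes $X_x\setminus C$ a coarse moduli space in the following sense. Locally, $\iota$ is induced by a holomorphic family of admissible bundles. Every holomorphic family of admissible bundles of type $x$ over a complex manifold induces a holomorphic map to $X_x\setminus C$.*

*Proof.* By Lemmas 6 and 7, the statement of Lemma 7 holds with $s_4$ replaced by any element of
$$\mathcal D=W_L\cup W_Ls_4W_L .$$
The group $W'=\langle s_i:i\neq3\rangle$ is the product of $\langle s_0,s_1,s_2\rangle\subset W_L$ and the permutation group of $E_4,\dots,E_9$. It is therefore contained in $\mathcal D$.

A point $P\in X_x\setminus C$ lies on at most one of $E_4,\dots,E_9$. So we can choose $w\in W'$ with $wP\in X^0_{wx}$ and put
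$$\iota(P)=w^{-1}\iota^0(wP).$$
Because $W'\subset\mathcal D$, this is independent of the choice of $w$, and $\iota$ commutes with $W'$.

The map $\iota$ also commutes with $s_3$. On $X_x^0$ this is Lemma 6. If $P\in E_j$ with $j\geq5$, let $w$ be the transposition $(4\,j)$. Both $wP$ and $ws_3P$ lie on the curve $E_4$ of their surfaces, and hence in the charts $X^0$. They are related by $ws_3w^{-1}=(3\,j)\in\mathcal D$. Thus
$$\iota^0(ws_3P)=ws_3w^{-1}\iota^0(wP),$$
which says that $\iota(s_3P)=s_3\iota(P)$. So $\iota$ commutes with $W$. By Lemma 5, it is surjective.

Suppose that $\iota(P)=\iota(P')$. After applying an element of $W'$, we may assume that $P\in X_x^0$. Choose $w\in W'$ with $wP'\in X^0_{wx}$. Then $w\iota^0(P)=\iota^0(wP')$ lies in $M^0_{wx}$. Since $w\in\mathcal D$, we get $wP\in X^0_{wx}$ and $\iota^0(wP)=\iota^0(wP')$. Hence $P=P'$.

The local families are the Hecke modifications of the families $\mathcal P_x(z_0,F)$.

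Conversely, consider a holomorphic family near a point of its base. By Lemma 5 and equivariance, we may assume that the member at this point has just one nontrivial fibre $z=z_0$. Nearby members are trivial on all fibres outside a small disc about $z_0$. There the standard trivialization and $\phi_1$ depend holomorphically on the parameters. By (9), so does $F=\frac1{2\pi i}\oint\phi_1\,dz$. The induced map to $X_x^0$ is therefore holomorphic. ∎

In particular, $\iota(P)$ is nontrivial on every fibre exactly when $P\in E_5\cup\dots\cup E_9$. The theorem allows $x(\delta)$ to be torsion, so it also covers the unnodal Halphen and rational elliptic surfaces.

**Step 4.** We write $x\equiv x'$ if $x(\delta)=x'(\delta)$ and $x-x'$ maps $Q$ into $\Omega$. The two point configurations then differ by a translation of $C$, so $X_x=X_{x'}$.

For a fixed value of $x(\delta)$, this relation holds exactly when the $T$-bundles underlying $\mathcal P_x$ and $\mathcal P_{x'}$ are isomorphic. Such an isomorphism multiplies $F$ by an element of $T$ and is compatible with Hecke modifications. Thus $M_x=M_{x'}$, compatibly with $\iota$.

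**Theorem 2 (The compatibility).** *Let $x,\dot x$ be nonresonant, with $x(\delta)=\dot x(\delta)$. Let $P\in X_x\setminus C$ and $\dot P\in X_{\dot x}\setminus C$. The bundles $\iota(P)$ and $\iota(\dot P)$ are related by a gauge transformation, after a translation of $\Sigma$, if and only if*
$$\dot x\equiv wx,\qquad \dot P=wP\qquad\text{for some }w\in W .$$

*Proof.* Sufficiency follows from Theorem 1, since a Hecke modification is a gauge transformation. For necessity, let $B:\mathcal P\to\dot{\mathcal P}$ be a gauge transformation between admissible bundles.

First consider $\Sigma_\infty$. A stable vector bundle on an elliptic curve becomes projectively trivial after an isogeny [A]. As $L$ has finite centre, both $L$-bundles become trivial after a further isogeny.

Suppose that $B$ has a pole of order $k>0$ along $\Sigma_\infty$. Its leading coefficient is a nonzero section of
$$\mathcal Hom(\mathrm{ad}\,\mathcal P,\mathrm{ad}\,\dot{\mathcal P})|_{\Sigma_\infty}\otimes N^k,$$
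where the normal bundle $N$ is non-torsion of degree zero. After the isogeny, this bundle is a sum of nontrivial line bundles of degree zero, which is a contradiction. The same argument applies to $B^{-1}$. So $B$ extends to an isomorphism across $\Sigma_\infty$.

Next consider the $\mu_5$-invariant formal meromorphic sections of $\mathrm{ad}\,\mathcal P$ along $\Sigma_0$. By Lemma 2, they include a copy of $\mathfrak t$. A leading coefficient of order $k$ is a section of
$$\bigoplus_{\beta\text{ real},\ d(\beta)=k}\mathcal L(x(\beta))\ \oplus\ \big(\mathfrak t\otimes\mathcal L(kx(\delta)/5)\big),$$
where the last summand occurs only for $5\mid k$. By nonresonance, it can be nonzero only if $k=0$, and then it lies in $\mathfrak t$. So the space of these sections is exactly $\mathfrak t$. The same is true for $\dot{\mathcal P}$.

It follows that, in adapted frames over a disc, $B$ normalizes $\mathfrak t$. The Laurent coefficients of $B^{\pm1}$ are holomorphic in $z$. Hence $B=\bar n\zeta^\nu b$, where $\bar n$ normalizes $T$ and $b$ is an invertible $T$-valued power series in $\zeta$ with holomorphic coefficients.

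Equivariance gives $n=\bar n\zeta^\nu\in\widehat N$. Its class $w\in W$ is locally constant in $z$, and hence constant. Thus $B$ extends to an isomorphism $H_n\mathcal P\to\dot{\mathcal P}$ on all of $\Sigma$, which preserves the $T$-reductions on $\Sigma_0$. Therefore $\dot x\equiv wx$ and $\iota(\dot P)=w\iota(P)$. Theorem 1 gives $\dot P=wP$. ∎

**Corollary.** *Assume that $x(\alpha_0),\dots,x(\alpha_8)$ are linearly independent over $\mathbb Z$ modulo $\Omega$. Let $w\in W$ be a translation and let $\dot x=wx$. Let $(z_0,F)$ represent $P\in X_x^0$, and let $\dot P\in X^0_{\dot x}$. Then* (L1), (L2) *are compatible for some $B$ and some representative of $\dot P$ if and only if $\dot P=wP$, which is the elliptic Painlevé equation.*

*Proof.* The map $x:Q\to C$ is injective, and $W$ acts faithfully on $Q$. So $x$ is nonresonant, and $w'x\equiv wx$ implies $w'=w$. Now apply Theorem 2. ∎

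For general $P$, the matrix $B$ is a product of constant matrices and factors (11), expressed in the smooth frames of Section 3. The role of the monodromy is played by the algebraic $E_8$-bundle on the semi-abelian surface $\Sigma^\circ/\mu_5$. Up to translation, it is constant along a $W$-orbit, and it distinguishes different orbits.

## A Discussion on instantons

This appendix gives an interpretation only, and nothing above depends on it.

As a real manifold, $\Sigma^\circ/\mu_5$ is the product of $\mathbb R$ and a three-torus. Admissible bundles are the holomorphic counterparts of $E_8$ instantons of charge $1/5$ on this space. At one end they tend to a flat connection in the maximal torus. At the other end they tend to an isolated commuting triple of order five [BFM].

Such fractional instantons were considered by Ohmori, Shimizu, Tachikawa and Yonekura [OSTY, §3.1]. Their index formula gives quaternionic dimension $30/5-8/2=2$. Removing the translations leaves complex dimension two, in agreement with Theorem 1. We have not proved the correspondence with anti-self-dual connections.

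We have also not treated surfaces with $(-2)$-curves. There the framing should be replaced by a Borel reduction on $\Sigma_0$. By analogy with [GS, D], we expect the $(-2)$-curves, which carry the Riccati solutions, to appear as subregular Springer fibres.
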